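\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\trk}{trk}
\DeclareMathOperator{\crk}{crk}
\DeclareMathOperator{\ext}{ext}

\title{A Rank Characterization of Noncommutative Circuit Size\\ for Tensor Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every homogeneous noncommutative polynomial $f$, the general circuit size of the tensor square $f\otimes f$ is determined up to a quasipolynomial by the ranks of the coefficient matrices of $f$. In $n$ variables and growing degree $d$, the square needs size $n^{\Omega(d)}$ if and only if every parse tree has a node of rank $n^{\Omega(d)}$. We also prove that the circuit size of the tensor product of $f$ with one fixed padded palindrome is polynomially equivalent to the branching program size of $f$. Both results hold over every field.

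Thus rank lower bounds for branching programs and for unique parse tree circuits lift to unrestricted circuits. The proof shows that crossing pairs of high rank matrices are the only obstruction to a good parse tree. We compress such a pair with a small automaton, and then apply the recent Euclidean pricing theorem.
\end{abstract}

\section{Introduction}

A noncommutative arithmetic circuit builds an element of the free algebra $\F\langle x_1,\dots,x_n\rangle$ from variables and scalars, using sums and ordered products. We write $\size(f)$ for the least number of vertices in a fan-in 2 circuit for $f$.

For algebraic branching programs (ABPs), Nisan \cite{nisan} gave a formula for the complexity of every homogeneous polynomial. It is the sum of the ranks of its prefix--suffix coefficient matrices. Lagarde, Malod and Perifel \cite{lmp} extended this to circuits with a unique parse tree. For general circuits, rank has given much less. Shastri and Willumsgaard \cite{sw} showed that a full rank coefficient matrix forces size $\Omega(nd)$, and Raz \cite{raz1} concurrently obtained $\Omega(d\sqrt n)$. The palindrome polynomial shows that $\Omega(nd)$ is the most that this hypothesis can give. Shastri and Willumsgaard therefore asked for a measure that separates the palindrome from the lifted identity polynomial of Hrube\v{s}, Wigderson and Yehudayoff \cite{hwy}.

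These two polynomials have since been separated, using the Euclidean pricing theorem of OpenAI \cite{oai}.

\begin{theorem}[Raz \cite{raz2}]\label{thm:raz}
For $n\ge2$ and even $d$, the polynomial $\sum_u uu$, where $u$ ranges over the monomials of degree $d/2$ in $n$ variables, has circuit size $n^{\Omega(d)}$.
\end{theorem}

This gives a hard polynomial, but no counterpart of Nisan's formula that says which polynomials are hard. We give such a counterpart for all tensor squares.

All our polynomials are nonzero and homogeneous, and $n,d\ge2$. For $u\in[n]^d$, let $f(u)$ be the coefficient of $x_{u_1}\cdots x_{u_d}$ in $f$. The \emph{tensor product} of two polynomials of degree $d$ is
\[
f\otimes g=\sum_{u,v}f(u)\,g(v)\;z_{u_1v_1}z_{u_2v_2}\cdots z_{u_dv_d}.
\]
For $I\subseteq[d]$, arrange the coefficients of $f$ in a matrix, with rows indexed by the letters in $I$ and columns by the remaining letters. Let $r_f(I)$ be its rank. A \emph{parse tree} is a binary tree with leaves $1,\dots,d$ from left to right. We identify each node with the interval of leaves below it. The \emph{tree rank} of $f$ is
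\[
\trk(f)=\min_{\text{parse trees }\mathcal T}\ \max_{I\in\mathcal T}\ r_f(I).
\]
It can be found by dynamic programming from $O(d^2)$ matrix ranks.

\begin{theorem}\label{thm:main}
Let $f$ have degree $d$ in $n$ variables over any field, and write $\trk(f)=n^w$. Then $\size(f\otimes f)=O(d\,n^{6w+2})$. If $w\ge1$, then also
\[
\size(f\otimes f)\ \ge\ \frac{1}{nd}\;n^{\Omega\left(w/\log(2d/w)\right)}.
\]
The implied constants are absolute.
\end{theorem}

In particular, $\trk(f)\le (nd\cdot\size(f\otimes f))^{O(\log d)}$. The circuit in the upper bound uses a single parse tree. So on tensor squares, using many parse trees and cancelling between them saves at most a quasipolynomial. When $w=\Omega(d)$, the two exponents agree up to a constant factor.

Our second theorem lifts Nisan's original measure, with only a polynomial loss. Define the \emph{padded palindrome}
\[
\Pi_{n,d}=\sum x_0^a\;u\;x_0^b\;u^{\mathrm{rev}}\;x_0^c .
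\]
The sum is over nonempty monomials $u$ in $x_1,\dots,x_n$ and over $a,b,c\ge0$ with $a+b+c+2|u|=d$. The recursion $P\mapsto\sum_{i\ge1}x_iPx_i$, started from each $x_0^b$, gives $\size(\Pi_{n,d})=O(nd^3)$.

\begin{theorem}\label{thm:abp}
Let $f$ have degree $d$ in $n$ variables over any field, and let $N=\max_p r_f([1,p])$. Then
\[
\frac{N^{\Omega(1)}}{nd}\ \le\ \size(f\otimes\Pi_{n,d})\ \le\ (Nnd)^{O(1)}.
\]
Moreover, a family with $n$ and $d$ polynomially bounded has polynomial size ABPs if and only if its tensor product with every family of the same degrees having polynomial size circuits again has polynomial size circuits.
\end{theorem}

The forward implication is essentially the Hadamard product construction of Arvind, Joglekar and Srinivasan \cite{ajs}. The converse says that no larger class has this property.

\subsection{Comparison with recent work}

Raz \cite{raz2} proves Theorem~\ref{thm:raz} and deduces exponential bounds for the determinant and the permanent. He also reports earlier independent exponential bounds by Liu and by Sra. His argument uses the exact form of the hard polynomial, in which every letter is one end of an identity matrix.

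We take the pricing theorem as a black box, and our Lemma~\ref{lem:dense} adapts his calculation. The new work is the reduction to that lemma from an arbitrary polynomial, about which only some ranks are known. These ranks may be far from full, and the matrices may have no visible structure. We recover Theorem~\ref{thm:raz} for $n\ge4$ and large $d$, with a worse constant. More generally, we estimate the complexity of every polynomial defined by a pattern of equalities between positions (Section~\ref{sec:more}).

\subsection{Future work}

We do not characterize $\size(f)$ for arbitrary $f$. Tree rank cannot do so, since $\Pi_{n,d}$ has small circuits and exponential tree rank (Remark~\ref{rem:square}). We also do not know whether the logarithm in Theorem~\ref{thm:main} is needed.

\section{Proof idea and notation}

Logarithms are to base 2. As in \cite{sw}, edges of a circuit may carry scalars. Extending the field preserves ranks and cannot increase circuit size. So in all lower bounds we assume that $\F$ is infinite.

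We need the rank between two sets of positions that do not cover the whole word. Let $t_{p,i}$, for $p\in[d]$ and $i\in[n]$, be commuting indeterminates. For disjoint $A,C\subseteq[d]$, let $M_f(A,C)$ be the matrix whose entry at $(a,c)\in[n]^A\times[n]^C$ is
\[
\sum_{u:\ u|_A=a,\ u|_C=c}f(u)\prod_{p\notin A\cup C}t_{p,u_p}.
\]
Let $r_f(A,C)$ be its rank over $\F(t)$. Thus $r_f(I)=r_f(I,[d]\setminus I)$, and $r_f(A,\emptyset)=1$.

Place $1,\dots,d$ on a circle. An \emph{arc} is a set of cyclically consecutive positions, possibly empty.

\begin{definition}[Crossing rank]
For $f,g$ of degree $d$, let
\[
\crk(f,g)=\max\ \min\{r_f(A,C),\ r_g(B,D)\},
\]
where the maximum is over disjoint arcs $A,B,C,D$ in this cyclic order. Let $\crk(f)=\crk(f,f)$.
\end{definition}

The proof has two halves. In Section~\ref{sec:tree} we show that small crossing rank gives a parse tree of small rank. In Sections~\ref{sec:compress} and~\ref{sec:price} we prove the following lower bound.

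\begin{theorem}\label{thm:cross}
If $f$ and $g$ have degree $d$ in at most $n$ variables each, then
\[
\crk(f,g)\le\bigl(nd\cdot\size(f\otimes g)\bigr)^{O(1)}.
\]
\end{theorem}

The two matrices in a crossing may come from different summands of $f$, and then $f$ itself can be easy. In $f\otimes f$ we can take one from each factor, so that they appear multiplied together. Pricing shows that such a product is hard when both matrices have nearly full rank on a logarithmic scale. To reach this case we hash the rows and columns. Computing one long hash value would need an automaton too large to be useful. We instead output a constant number of short hash values, and forget each one before starting the next.

We record three basic facts. Part (b) of the first is a version of an inequality for slices of 3-tensors in \cite{bclsz}.

\begin{lemma}\label{lem:rank}
Let $A,B,C\subseteq[d]$ be disjoint.
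\begin{enumerate}
\item[(a)] The function $r_f$ is symmetric and monotone in each argument, and $r_f(A,C)\le n^{|A|}$.
\item[(b)] $r_f(A,B\cup C)\le r_f(A,B)\,r_f(A,C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A'\subseteq A$, the rows of $M_f(A',C)$ are $\F(t)$-linear combinations of the rows of $M_f(A,C)$. The rest of (a) is clear.

For (b), let $K$ be generated over $\F$ by the $t_{p,i}$ with $p\notin A\cup B\cup C$. Choose a set $\Omega\subseteq[n]^B$ of $r_f(A,B)$ columns that span the column space of $M_f(A,B)$. For $b\in[n]^B$, let $M_b$ be the submatrix of $M_f(A,B\cup C)$ formed by the columns that read $b$ on $B$. It is a matrix over $K$ and a specialization of $M_f(A,C)$, so its rank is at most $r_f(A,C)$.

Column $b$ of $M_f(A,B)$ is a combination of the columns of $M_b$, whose coefficients are distinct monomials in the $t_{p,i}$ with $p\in C$. So a row vector over $K$ annihilates this column if and only if it annihilates $M_b$. If it does so for every $b\in\Omega$, then it does so for every $b$. Hence the left kernel of $M_f(A,B\cup C)$ has codimension at most $|\Omega|\,r_f(A,C)$.
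\end{proof}

\begin{lemma}[cf.\ \cite{lmp}]\label{lem:upper}
$\size(f)=O(dn\trk(f)^3)$.
\end{lemma}

\begin{proof}
Fix an optimal tree. For a node $I$, let $U_I$ be the span of the polynomials obtained from $f$ by fixing and deleting the letters outside $I$. Its dimension is $r_f(I)$. If $I$ has children $I'$ and $I''$, then $U_I\subseteq U_{I'}\otimes U_{I''}$, because fixing the letters of either child gives an element of the other child's space. So $O(\trk(f)^3)$ gates compute a basis of $U_I$ from bases at the children. A leaf needs at most $\trk(f)$ linear forms, and $f$ spans the space at the root.
\end{proof}

\begin{lemma}[cf.\ \cite{ajs}]\label{lem:subst}
Replace each variable of a polynomial $h$ by a $W\times W$ matrix whose entries have circuit size at most $e$, where $e\ge1$. Every entry of the resulting matrix has circuit size $O(eW^3\size(h))$.
\end{lemma}

\begin{proof}
Run the circuit on matrices. A leaf costs $O(eW^2)$ vertices and a gate costs $O(W^3)$.
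\end{proof}

\section{Construction of a parse tree}\label{sec:tree}

Fix $f$, and put
\[
\mu(A,C)=\log r_f(A,C),\qquad \nu=\log n,\qquad \gamma=\log\crk(f),\qquad \beta=\gamma+\nu .
\]
Note that $\nu\le\beta\le d\nu$. By Lemma~\ref{lem:rank}, the function $\mu$ is symmetric, it is monotone and subadditive in each argument, and $\mu(A,C)\le|A|\nu$. For disjoint arcs $A,B,C,D$ in cyclic order,
\begin{equation}\label{eq:nocross}
\mu(A,C)\le\gamma\quad\text{or}\quad\mu(B,D)\le\gamma .
\end{equation}
Let $k=\lceil\log(d\nu/\beta)\rceil$ and $\lambda=(k+3)\beta$. We first locate good places to cut. The repeated halving is similar to the one used for paths in Gromov hyperbolic spaces.

\begin{claim}\label{cl:gap}
Let $L,P,R$ be consecutive intervals, possibly empty, with $\mu(L,R)\le\gamma$. Then $P$ splits into a prefix $P'$ and a suffix $P''$, possibly empty, such that $\mu(L\cup P',P''\cup R)\le\lambda$.
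\end{claim}

\begin{proof}
Split $P$ into a left half $P_1$ and a right half $P_2$. By \eqref{eq:nocross}, either $\mu(L,P_2)\le\gamma$ or $\mu(P_1,R)\le\gamma$. In the first case move $P_2$ into $R$. Otherwise move $P_1$ into $L$. This halves $P$, rounding up, and raises $\mu(L,R)$ by at most $\gamma$.

After $k$ steps, $\mu(L,R)\le(k+1)\gamma$ and $|P|\le d/2^k+1$. Moving the rest of $P$ into $L$ costs at most $|P|\nu\le2\beta$.
\end{proof}

Cutting recursively could let the ranks accumulate with the depth. We avoid this by observing that an interval with large rank to the outside can be cut into blocks that each have small rank to the outside.

\begin{lemma}\label{lem:tree}
$\log\trk(f)\le3\lambda+3\beta=O\bigl(\beta\log(2d\nu/\beta)\bigr)$.
\end{lemma}

\begin{proof}
Write $\ext(I)=\mu(I,[d]\setminus I)$ and $\theta=2\lambda+2\beta$. We prove the following by induction on the length of a nonempty interval $I$. If $\ext(I)\le\theta+\nu$, then there is a tree on $I$ in which every node $J$ has $\ext(J)\le\theta+\nu+\lambda$. Since $\ext([d])=0$, the lemma follows. The case $|I|=1$ is clear.

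\textbf{Case 1: $\ext(I)\le\theta$.}
Split off the last position of $I$. By monotonicity and subadditivity, both parts have $\ext$ at most $\theta+\nu$. Apply the induction hypothesis to each.

\textbf{Case 2: $\ext(I)>\theta$.}
Let $E=[d]\setminus I$, which is an arc. Going from left to right, repeatedly remove from $I$ the shortest prefix $P$ with $\mu(P,E)>\gamma$. This gives pieces $P_1,\dots,P_\ell$ and a possibly empty remainder $Q$, with
\[
\gamma<\mu(P_i,E)\le\beta,\qquad \mu(Q,E)\le\gamma .
\]
Let $L_i$ and $R_i$ be the parts of $I$ before and after $P_i$. The arcs $L_i,P_i,R_i,E$ are in cyclic order, so \eqref{eq:nocross} gives $\mu(L_i,R_i)\le\gamma$. By Claim~\ref{cl:gap}, we can cut $I$ inside $P_i$, or at one of its ends, so that the two sides $I_i^-$ and $I_i^+$ satisfy $\mu(I_i^-,I_i^+)\le\lambda$.

These $\ell$ cuts divide $I$ into blocks, of which we discard the empty ones. A block $J$ meets at most two of $P_1,\dots,P_\ell,Q$, so $\mu(J,E)\le2\beta$. The value of $\mu$ between $J$ and the part of $I$ on its left is at most $\lambda$, and likewise on its right. Hence $\ext(J)\le\theta$. In particular $J\ne I$, and the induction hypothesis gives a tree on $J$.

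Join the trees of the blocks one at a time, from left to right. Each new node is $I$ or some $I_i^-$, and
\[
\ext(I_i^-)\le\mu(I_i^-,E)+\mu(I_i^-,I_i^+)\le\ext(I)+\lambda\le\theta+\nu+\lambda. \qedhere
\]
\end{proof}

\section{Compressing a coefficient matrix}\label{sec:compress}

In this section we consider words of a fixed length $a\le d$.

\begin{definition}
An \emph{$(m,q)$-hash} is specified by cuts $0=p_0<p_1\le\dots\le p_m\le a$, functions $\eta_p:[n]\to\mathbb Z_q$, and scalars $\tau_{p,i}\in\F$. For $u\in[n]^a$, define $h(u)\in\mathbb Z_q^m$ by
\[
h(u)_j=\sum_{p_{j-1}<p\le p_j}\eta_p(u_p).
\]
The hash is the linear map $\varphi:\F^{[n]^a}\to\F^{\mathbb Z_q^m}$ given on basis vectors by
\[
\varphi(e_u)=\Bigl(\prod_p\tau_{p,u_p}\Bigr)e_{h(u)}.
\]
\end{definition}

An automaton can apply a hash while remembering only its position and one element of $\mathbb Z_q$.

\begin{lemma}\label{lem:hash}
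Let $b,m,q$ be positive integers with $q\ge4ndb$. If $U\subseteq\F^{[n]^a}$ is a subspace of dimension at least $(2db)^m$, then $\dim\varphi(U)\ge b^m$ for some $(m,q)$-hash $\varphi$.
\end{lemma}

\begin{proof}
Put $G=2db$. Order words by the injective weight $\omega(u)=\sum_p u_pn^p$. The leading word of a nonzero vector is the heaviest word in its support. By Gaussian elimination, the vectors of $U$ have $\dim U$ distinct leading words. Let $\Omega$ consist of exactly $G^m$ of them.

\textbf{Choosing the cuts.}
For a word $v$, let $N(v)$ count the words of $\Omega$ with prefix $v$. For $u\in\Omega$ and $j\in[m]$, let $p_j(u)$ be the length of the shortest prefix $v$ of $u$ with $N(v)\le G^{m-j}$. Then $1\le p_1(u)\le\dots\le p_m(u)\le a$. Some tuple $(p_1,\dots,p_m)$ is shared by a set $\Omega'\subseteq\Omega$ of at least $G^m/d^m=(2b)^m$ words. We use these cuts. They divide the first $p_m$ letters of a word into $m$ segments, some possibly empty.

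Fix the first $j-1$ segments $v$ of a word in $\Omega'$. We claim that at most $nG\le q/2$ different $j$th segments follow $v$ in $\Omega'$. This is clear if $p_j=p_{j-1}$. Otherwise, we have $N(v)\le G^{m-j+1}$, while every prefix $v'$ of length $p_j-1$ of a word in $\Omega'$ has $N(v')>G^{m-j}$. So fewer than $G$ such prefixes extend $v$, and each has at most $n$ next letters.

\textbf{Choosing the functions.}
Pick all values $\eta_p(i)$ independently and uniformly. Call $u\in\Omega'$ \emph{good} if, for every $j$, its $j$th segment has a different sum from every other $j$th segment that follows the same first $j-1$ segments in $\Omega'$.

Two distinct $j$th segments have the same sum with probability $1/q$. So each of the $m$ conditions holds with probability at least $1/2$. They involve disjoint sets of positions and are therefore independent. Hence some choice gives at least $2^{-m}|\Omega'|\ge b^m$ good words.

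A word of $\Omega'$ is determined by its first $p_m$ letters. So two good words differ in some segment, and the first such segment shows that their values under $h$ differ.

\textbf{Choosing the scalars.}
Set $\tau_{p,i}=\xi^{\,in^p}$ for a nonzero $\xi\in\F$. For each good $u$, take $v_u\in U$ with leading word $u$ and leading coefficient 1. Then $\xi^{-\omega(u)}\varphi(v_u)$ is a polynomial in $\xi^{-1}$ with constant term $e_{h(u)}$. These constant terms are linearly independent. Hence the vectors $\varphi(v_u)$ are independent for all but finitely many $\xi$.
\end{proof}

\section{Pricing two crossing matrices}\label{sec:price}

We use two known results. The first is the structure theorem of \cite{hwy}, in the form given in \cite[Lemmas 3.2 and 3.3]{raz2}.

\begin{theorem}[\cite{hwy}]\label{thm:hwy}
Let $T$ be homogeneous of degree $\Delta\ge2$, with a circuit of size $s$. Then its coefficient tensor is a sum of $O(s\Delta^2)$ products $P\otimes P'$. In each product, $P$ is a tensor on an interval $J$ with $\Delta/3\le|J|\le2\Delta/3$, and $P'$ is a tensor on the remaining positions.
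\end{theorem}

The second is the planar case of the pricing theorem, as stated in \cite[Theorem 2]{raz2}. A \emph{placed tensor} is a tensor with a point of $\mathbb R^2$, called a site, assigned to each index. Indices at the same site are read as one index. One-dimensional indices may be added or dropped.

\begin{theorem}[Euclidean pricing \cite{oai}]\label{thm:price}
Over every field there is a function $H$ from placed tensors to $\{-\infty\}\cup\mathbb R_{\ge0}$ with the following properties.
\begin{enumerate}
\item $H(T\otimes T')=H(T)+H(T')$ for tensors on disjoint sets of indices.
\item Applying a linear map at each site does not increase $H$.
\item The $q\times q$ identity matrix, with its indices at $y$ and $y'$, has price $\|y-y'\|\log q$.
\item For tensors of the same format and placement, $H(T_1+\dots+T_\ell)\le\max_jH(T_j)+\delta\log\ell$. Here $\delta$ is half the perimeter of the convex hull of the sites.
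\item For a fixed format and placement, each set $\{T:H(T)\le b\}$ is Zariski closed.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:dense}
Let $T$ have degree $4m$ in $q$ variables. Suppose that
\[
T(u_1u_2u_3u_4)=M(u_1,u_3)\,M'(u_2,u_4)
\]
for all words $u_1,\dots,u_4$ of length $m$, where $M$ and $M'$ have rank at least $R$. Then
\[
4\log R\le\tfrac{15}{4}\,m\log q+3\log\bigl(m^2\size(T)\bigr)+O(1).
\]
\end{lemma}

\begin{proof}
Place the four blocks of $m$ positions at $(1,0)$, $(0,1)$, $(-1,0)$ and $(0,-1)$, in this order. Write $y_p$ for the site of position $p$. Here $\delta=2\sqrt2<3$. Each of $M$ and $M'$ can be mapped to an $R\times R$ identity matrix between two opposite sites. Hence $H(T)\ge4\log R$.

Consider a term $P\otimes P'$ from Theorem~\ref{thm:hwy}, with interval $J$. Let $\sigma=\frac1m\sum_{p\in J}y_p$. We claim that $\|\sigma\|_1\ge1$. Replacing $J$ by the complementary arc changes only the sign of $\sigma$, so for this claim we may assume $m\le|J|\le2m$. Such an arc meets at most three blocks. If it meets three, then it contains the middle one and misses the opposite one, so one coordinate of $\sigma$ is $\pm1$. Otherwise it lies in two adjacent blocks, and $\|\sigma\|_1=|J|/m\ge1$. It follows that the Euclidean norm satisfies $\|\sigma\|^2\ge1/2$.

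Put $z=\sigma/2$. For each $p\in J$, take a $q\times q$ identity matrix between $y_p$ and $z$. Contracting the indices at $z$ with $P$ leaves $P$ at the original sites. The same construction at $-z$ gives $P'$. For a unit vector $y$,
\[
\|y-z\|\le\tfrac12\bigl(1+\|y-z\|^2\bigr)=1-\langle y,z\rangle+\tfrac12\|z\|^2 .
\]
Since the $y_p$ sum to zero, properties 1--3 give
\begin{align*}
H(P\otimes P')&\le\Bigl(\sum_{p\in J}\|y_p-z\|+\sum_{p\notin J}\|y_p+z\|\Bigr)\log q\\
&\le\bigl(4-2\langle\sigma,z\rangle+2\|z\|^2\bigr)m\log q\\
&=\bigl(4-\tfrac12\|\sigma\|^2\bigr)m\log q\ \le\ \tfrac{15}{4}\,m\log q .
\end{align*}
There are $O(m^2\size(T))$ terms, so property 4 finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Let $s=\size(f\otimes g)$ and $R=\crk(f,g)^{1/2}$. Put
\[
m=40,\qquad b=\bigl\lfloor R^{1/m}/(4d^2)\bigr\rfloor,\qquad q=8nd^2b .
\]
It suffices to prove $b\le(snd)^{O(1)}$, so assume $b\ge1$.

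Take arcs $A,B,C,D$ that attain the crossing rank. At most one of them wraps around from $d$ to 1. By Lemma~\ref{lem:rank}(b), we can replace it by one of its two intervals and keep both ranks at least $R$. So all four arcs are nonempty intervals. Exchanging $f$ and $g$ and renaming if necessary, they occur from left to right as $A,B,C,D$.

Specialize the indeterminates in $M_f(A,C)$ to scalars that preserve its rank. Do the same, separately, for $M_g(B,D)$. Both ranks are at least $(4d^2b)^m$. For each matrix, apply Lemma~\ref{lem:hash} to the column space with parameter $2db$. This leaves rank at least $(2db)^m$. Then apply it to the row space of the result with parameter $b$. We obtain an $(m,q)$-hash on each of the four intervals, and hashed matrices $M,M'$ of rank at least $b^m$. Let $T$ be the polynomial that they define as in Lemma~\ref{lem:dense}.

We obtain $T$ from $f\otimes g$ by an automaton with states $(p,h)\in\{0,\dots,d\}\times\mathbb Z_q$. In state $(p-1,h)$ it reads a letter $z_{ij}$ and advances to position $p$, as follows.
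\begin{itemize}
\item If $p\in A\cup C$, it multiplies by the scalar chosen for $t_{p,j}$ in $M_g(B,D)$, and by the scalar $\tau_{p,i}$ of the current hash. Unless the last cut of that hash has been passed, it adds $\eta_p(i)$ to $h$. Then, once for each cut at $p$, it outputs the variable indexed by $h$ and resets $h$ to 0.
\item If $p\in B\cup D$, it does the same with the roles of $(f,i)$ and $(g,j)$ exchanged.
\item At any other position, it multiplies by the scalars chosen for $t_{p,i}$ in $M_f(A,C)$ and for $t_{p,j}$ in $M_g(B,D)$.
\end{itemize}
Each entry of a transition matrix is a scalar times a monomial of degree at most $m$. After substituting these matrices in $f\otimes g$, the entry from $(0,0)$ to $(d,0)$ is $T$. By Lemma~\ref{lem:subst}, $\size(T)=O(d^3q^3s)$.

Lemma~\ref{lem:dense} now gives
\[
160\log b\le150\log q+9\log q+O(\log(sd)).
\]
Since $\log q=\log b+\log(8nd^2)$, we conclude that $\log b=O(\log(snd))$.
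\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Matrix rank is multiplicative under Kronecker products, so $\trk(f\otimes f)=\trk(f)^2$. Lemma~\ref{lem:upper} gives the upper bound.

For the lower bound, use the notation of Section~\ref{sec:tree}. Put $x=\beta/(d\nu)$ and $\alpha=w/d$, both in $(0,1]$. Lemma~\ref{lem:tree} says that $\alpha=O(x\log(2/x))$. In particular $\alpha=O(\sqrt x)$, so $\log(2/x)=O(\log(2/\alpha))$. Therefore $x=\Omega(\alpha/\log(2/\alpha))$, that is,
\[
\beta=\Omega\Bigl(\frac{w\log n}{\log(2d/w)}\Bigr).
\]
On the other hand, Theorem~\ref{thm:cross} gives $\beta=O\bigl(\log(nd\cdot\size(f\otimes f))\bigr)$. Comparing the two estimates proves the theorem.
\end{proof}

\section{Lifting branching program lower bounds}

The padded palindrome has large rank between any two disjoint intervals $B,D$ of the same length $k\ge1$. To see this, fix all other letters to $x_0$ and keep the rows and columns that avoid $x_0$. The result is a permutation matrix. Hence
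\begin{equation}\label{eq:pal}
r_{\Pi_{n,d}}(B,D)\ge n^k .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:abp}]
Choose $p$ with $r_f([1,p])=N$, and let $k=\lfloor\frac14\log_nN\rfloor$. If $k=0$, then $N<n^4$ and the lower bound is trivial. Otherwise $p\ge4k$ and $d-p\ge4k$, because $N\le n^{\min(p,d-p)}$. Take
\[
A=[1,p-k],\qquad B=[p-k+1,p],\qquad C=[p+1,d-k],\qquad D=[d-k+1,d].
\]
Lemma~\ref{lem:rank} gives $r_f(A,C)\ge N/n^{2k}\ge n^k$. Together with \eqref{eq:pal}, this shows $\crk(f,\Pi_{n,d})\ge n^k\ge N^{1/4}/n$. Theorem~\ref{thm:cross} gives the lower bound.

By Nisan's theorem \cite{nisan}, the smallest homogeneous ABP for $f$ has $W=\sum_{p=0}^dr_f([1,p])$ vertices, and $N\le W\le(d+1)N$. So there are $W\times W$ scalar matrices $Y_1,\dots,Y_n$ such that $f(u)$ is a fixed entry of $Y_{u_1}\cdots Y_{u_d}$. For any $g$ of degree $d$, substitute $\sum_iY_iz_{ij}$ for its $j$th variable. The same entry of the result is $f\otimes g$. By Lemma~\ref{lem:subst},
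\[
\size(f\otimes g)=O(nW^3\size(g)).
\]
This proves the upper bound and the forward implication of the last assertion. The converse follows from the lower bound.
\end{proof}

\begin{remark}\label{rem:square}
By \eqref{eq:pal}, $\crk(\Pi_{n,d})\ge n^{\lfloor d/4\rfloor}$. So for large $d$, Theorem~\ref{thm:cross} shows that $\Pi_{n,d}\otimes\Pi_{n,d}$ needs size $n^{\Omega(d)}$. Lemma~\ref{lem:upper} then gives $\trk(\Pi_{n,d})=n^{\Omega(d)}$. Since $\Pi_{n,d}$ has small circuits, the square in Theorem~\ref{thm:main} cannot be dropped.
\end{remark}

\section{On patterns and approximation}\label{sec:more}

Many natural polynomials are already tensor squares. Let $\pi$ be a partition of $[d]$. Let $f_{\pi,n}$ be the sum of all monomials in $n$ variables that are constant on each part of $\pi$. An interval \emph{cuts} a part if the part has positions both inside and outside it. Let $w(\pi)$ be the minimum, over parse trees, of the largest number of parts cut by a node.

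\begin{corollary}
For every $n\ge4$ and every partition $\pi$ with $w=w(\pi)\ge1$,
\[
\frac1{nd}\,n^{\Omega(w/\log(2d/w))}\ \le\ \size(f_{\pi,n})\ \le\ O(d\,n^{3w+1}).
\]
\end{corollary}

\begin{proof}
The coefficient matrix across an interval is a Kronecker product with one factor for each part. The factor has rank $n$ if the part is cut, and rank 1 otherwise. So $\trk(f_{\pi,n})=n^w$, and Lemma~\ref{lem:upper} gives the upper bound.

Let $k=\lfloor\sqrt n\rfloor\ge n^{1/3}$. Setting all but $k^2$ variables to zero gives $f_{\pi,k^2}=f_{\pi,k}\otimes f_{\pi,k}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

The palindrome pattern pairs $p$ with $d+1-p$. It has $w=1$, as we see by removing positions alternately from the two ends. The lifted identity pattern pairs $p$ with $p+d/2$. It has $w\ge d/3$, because every parse tree has a node of length between $d/3$ and $2d/3$. The two polynomials in the question of \cite{sw} thus lie at opposite ends of one scale.

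Finally, let $\F$ be algebraically closed. The \emph{border size} of a polynomial is the least $s$ such that it lies in the Zariski closure of the polynomials of circuit size at most $s$.

\begin{corollary}
The lower bounds in Theorems~\ref{thm:main}, \ref{thm:abp} and~\ref{thm:cross} hold for border size. In particular, if $f\otimes f$ has border size $s$, then $\size(f\otimes f)\le(snd)^{O(\log d)}$.
\end{corollary}

\begin{proof}
The automaton in the proof of Theorem~\ref{thm:cross} defines a linear map on polynomials. It sends every polynomial of size at most $s$ to a tensor of order $4m$ with circuit size $O(d^3q^3s)$. The proof of Lemma~\ref{lem:dense} bounds the price of all such tensors from above. By property 5 of Theorem~\ref{thm:price}, the same bound holds on their closure, which contains $T$. The remaining steps are unchanged. They give $\trk(f)\le(snd)^{O(\log d)}$, and Lemma~\ref{lem:upper} then gives the exact circuit.
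\end{proof}

\end{document}
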